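\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\fst}{in}
\DeclareMathOperator{\lst}{out}
\DeclareMathOperator{\back}{back}

\title{Almost Linear Cycles of Well-Linked Sets and\\ Congestion-Two Brambles in Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{bramble} in a digraph is a family of strongly connected subgraphs, any two of which intersect or are joined by arcs in both directions. Its \emph{congestion} is the largest number of elements sharing a vertex.

Undirected treewidth $k$ forces a bramble of congestion $2$ and order $\widetilde\Omega(\sqrt k)$. The reason is that it forces a path-of-sets system of nearly linear width. In digraphs, the known constructions of both objects lose large powers: the best bound for congestion $2$ is about $k^{1/92}$.

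We prove that directed treewidth $k$ forces a cycle of $k^{\gamma}$ vertex-disjoint well-linked sets of width $k^{1-\varepsilon}$, for every $\varepsilon>0$ and some $\gamma(\varepsilon)>0$. We deduce that it forces a bramble of congestion $2$ and order $k^{1/2-o(1)}$. It also forces a half-integral subdivision of every digraph with $k^{1-o(1)}$ vertices and in- and out-degrees at most two, and in particular of the cylindrical grid of order $k^{1/2-o(1)}$. The exponents $1$ and $1/2$ are optimal.
\end{abstract}

\section{Introduction}

Directed treewidth \cite{JRST,Reed} measures how hard it is to break a digraph into small strong components. Its natural obstruction is a \emph{bramble}: a family of strongly connected subgraphs, any two of which intersect or are joined by arcs in both directions. The \emph{order} of a bramble is the least number of vertices meeting all its elements. Its \emph{congestion} is the largest number of elements containing one vertex. Brambles of constant congestion are the ones useful for routing. Congestion $1$ cannot be guaranteed, as grids show.

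For undirected graphs, Grohe and Marx \cite{GM} showed that brambles of polynomial size cannot in general have order much above the square root of the treewidth $k$. Hatzel, Komosa, Pilipczuk and Sorge \cite{HKPS} attained order $\widetilde\Omega(\sqrt k)$ with congestion $2$. They rely on the theorem of Chekuri and Chuzhoy \cite{CC} that there is a long path-of-sets system whose width is nearly \emph{linear} in $k$.

Much less is known for digraphs. Masa\v r\'ik, Pilipczuk, Rz\k{a}\.zewski and Sorge \cite{MPRS} obtained a bramble of size $t$ and congestion $8$ from directed treewidth $O(t^{48}\log^{13}t)$. Campos, Lopes, Nogueira and Sau \cite{CLNS} obtained congestion $2$ from $O(t^{96}\log^{23}t)$, and proposed closing the gap to the quadratic lower bound. Polynomial bounds for the Directed Grid Theorem \cite{KK} were announced recently \cite{CILNS,LPZ}. The better one, $O(t^{92}\log^{15}t)$, also applies to brambles of congestion $2$. Both proofs pass through the \emph{cycles of well-linked sets} of Hatzel, Kreutzer, Milani and Muzi \cite{HKMM}, the directed counterpart of path-of-sets systems (Definition~\ref{def:cycle}), and both lose a large power of the width. Routing structures of nearly linear size and constant congestion are known for planar and minor-free digraphs \cite{CEP,CSS}.

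Our main result is a directed path-of-sets theorem with almost linear width.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there are $\gamma>0$ and $k_0$ such that every digraph of directed treewidth at least $k\ge k_0$ contains a cycle of well-linked sets of length $\lceil k^\gamma\rceil$ and width at least $k^{1-\varepsilon}$.
\end{theorem}

The proof rests on a dichotomy. Either the flows between the terminals pass through many well-linked sets in series, or they can be covered cheaply by cells of small boundary. In the second case we describe the flows by a short random walk on well-linked pieces. Rounding this walk to sparse random supports makes room for many disjoint well-linked sets. In the first case we use the series of sets to reserve a return route, and apply the dichotomy once more away from that route.

A \emph{half-integral subdivision} of a digraph $F$ maps the vertices of $F$ to distinct \emph{branch vertices} and its arcs to corresponding paths. No path has a branch vertex in its interior, and every other vertex lies on at most two paths. Combining Theorem~\ref{thm:main} with the cut-matching game, in the manner of \cite{HKPS}, gives the following.

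\begin{theorem}\label{thm:apps}
Every digraph of directed treewidth at least $k$ contains
\begin{enumerate}
\item[(a)] a half-integral subdivision of every loopless digraph with at most $k^{1-o(1)}$ vertices and all in- and out-degrees at most two, and in particular of the cylindrical grid of order $k^{1/2-o(1)}$;
\item[(b)] a bramble of congestion $2$ and order $k^{1/2-o(1)}$ whose elements pairwise intersect.
\end{enumerate}
\end{theorem}

A bidirected cubic expander on $n$ vertices has directed treewidth $\Omega(n)$. A bramble of congestion $c$ in it has only $O(c^2n)$ pairs of elements. So the exponent of the width in Theorem~\ref{thm:main} and the exponents in Theorem~\ref{thm:apps} are optimal. In particular, the exponent in the problem of \cite{CLNS} is $2$ for every constant congestion $c\ge2$, and so is the exponent of the half-integral grid theorem \cite{KKK}. Our loss is $k^{o(1)}$ rather than polylogarithmic. We do not improve the exponent of the integral Directed Grid Theorem.

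Sections~\ref{sec:pre} and~\ref{sec:split} contain the tools, and Sections~\ref{sec:cells} and~\ref{sec:round} establish the dichotomy. Theorem~\ref{thm:main} is proved in Section~\ref{sec:close} and Theorem~\ref{thm:apps} in Section~\ref{sec:apps}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and basic definitions}

Paths are directed, and a \emph{linkage} is a set of vertex-disjoint paths. Families may have repeated members. For a family $\PP$ of paths, $\fst(\PP)$ and $\lst(\PP)$ are the families of first and last vertices. The \emph{congestion} of $\PP$ is the largest number of members through a vertex. A \emph{segment} of $\PP$ in a vertex set $Y$ is a maximal subpath of a member that stays in $Y$. A vertex set is \emph{closed} if no arc leaves it. An $A$--$B$ separator may contain vertices of $A\cup B$.

\begin{definition}[well-linked]
A pair $(A,B)$ of vertex sets is \emph{$\alpha$-connected} if, for all $A'\subseteq A$ and $B'\subseteq B$, every $A'$--$B'$ separator has size at least $\alpha\min(|A'|,|B'|)$. It is \emph{well-linked} if it is $1$-connected. A set $X$ is well-linked if $(X,X)$ is.
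\end{definition}

We need only one fact about directed treewidth: if it is at least $k$, then there is a well-linked set of size $\Omega(k)$ \cite{Reed,KK}.

\begin{definition}[cycle of well-linked sets]\label{def:cycle}
A \emph{cycle of well-linked sets} of length $\ell$ and width $w$ consists of disjoint subgraphs $S_1,\dots,S_\ell$, called \emph{clusters}, with disjoint $w$-sets $A_i,B_i\subseteq V(S_i)$. The pair $(A_i,B_i)$ is well-linked in $S_i$, and there is a perfect matching of arcs from $B_i$ to $A_{i+1}$, with indices modulo $\ell$.
\end{definition}

This is the notion of \cite{HKMM}, with connecting paths of length one.

We argue along a sequence of instances with $k\to\infty$, and all assertions are for large $k$. A quantity is \emph{small} if it is at most $k^{o(1)}$, and $f\lesssim g$ means that $f/g$ is small. The letter $\delta$ denotes a positive constant sufficiently close to $0$. A quantity is \emph{thick} if it is at least $k^{1-O(\delta)}$, with an absolute implied constant. If a statement holds for every fixed value of a parameter, it also holds when the parameter tends to its limit slowly enough with $k$.

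\subsection{Linked pairs}

Let $\mu,\nu$ be probability distributions on the vertices of a digraph $H$. Sets and families stand for their uniform distributions. Let $\varphi(S)$ be the probability that $H-S$ has no $a$--$b$ path, for independent $a\sim\mu$ and $b\sim\nu$. We call $(\mu,\nu)$ \emph{$s$-linked} in $H$ if $\varphi(S)\le|S|/s$ for all $S\subseteq V(H)$. We use three simple facts.
\begin{enumerate}
\item[(L1)] If $(\mu,\nu)$ is $s$-linked, $\mu'\le\mu/\alpha$ and $\nu'\le\nu/\beta$, then $(\mu',\nu')$ is $\alpha\beta s$-linked. By Menger's theorem, their supports are joined by at least $\alpha\beta s$ disjoint paths.
\item[(L2)] If $(\mu,\nu)$ and $(\nu,\xi)$ are linked, then so is $(\mu,\xi)$, and the reciprocals of the parameters add. Prolonging one side of a pair along $n$ paths of congestion $\Delta$ adds $\Delta/n$ to the reciprocal.
\item[(L3)] If $A,M,B$ are $w$-sets and $(A,M)$, $(M,B)$ are $s$-linked, then $(A,B)$ is $s/(2w)$-connected.
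\end{enumerate}
For (L3), note that an $A'$--$B'$ separator separates $A'$ from half of $M$, or half of $M$ from $B'$.

\begin{lemma}\label{lem:stable}
For all $H,\mu,\nu$ and $t>0$ there is a set $S_0$ of at most $t$ vertices with the following property. Suppose $\mu'\le\mu/\alpha$, $\nu'\le\nu/\beta$, and in $H-S_0$ every vertex of the support of $\mu'$ reaches every vertex of the support of $\nu'$. Then $(\mu',\nu')$ is $\alpha\beta t$-linked in $H$.
\end{lemma}
\begin{proof}
Choose $S_0$ maximizing $\varphi(S_0)-|S_0|/t$. Comparison with $\emptyset$ gives $|S_0|\le t$. Deleting a further set $S$ increases $\varphi$ by at most $|S|/t$.
\end{proof}

\subsection{Chains}

A \emph{chain} of length $n$ consists of subgraphs $R_1,\dots,R_n$, its \emph{links}, and distributions $\mu_0,\dots,\mu_n$ with supports of size $\lesssim k$. We require that $(\mu_{i-1},\mu_i)$ is $s$-linked in $R_i$ for a thick $s$, and that only consecutive links intersect. It is an \emph{$A$--$B$ chain} if $\mu_0$ is supported on $A$ and $\mu_n$ on $B$. In a \emph{cyclic} chain, $\mu_0=\mu_n$ and $R_n,R_1$ count as consecutive. Lengths will always be small, so by (L2) we can shorten a chain by merging links.

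A \emph{strict chain} consists of disjoint \emph{blocks} $T_i$ with $w$-sets $A_i,B_i\subseteq V(T_i)$, where $w\lesssim k$. Each $(A_i,B_i)$ is $s$-linked in $T_i$ for a thick $s$, and arcs match $B_i$ perfectly to $A_{i+1}$. The $A$--$B$ and cyclic versions are defined in the same way.

\begin{lemma}\label{lem:tidy}
Let $\ell\ge2$ be small.
\begin{enumerate}
\item[(a)] An $A$--$B$ chain or cyclic chain of length $3\ell$ contains a strict chain of the same kind and of length $\ell$.
\item[(b)] A cyclic strict chain of length $6\ell$ contains a cycle of well-linked sets of length $\ell$ and thick width.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $N\lesssim k$ bound the supports. All atoms are at most $1/s$, so each $\mu_i$ has at least $s/2$ atoms of mass at least $1/(2N)$. By (L1) we may assume that $\mu_i$ is uniform on a thick set $X_i$.

We keep $R_1,R_4,R_7,\dots$ and replace each intervening pair $R_i,R_{i+1}$ by a linkage. We use the stable marriage proof of Pym's linkage theorem (see \cite{DT}). By (L1), take a thick $X_{i-1}$--$X_i$ linkage in $R_i$, and a thick linkage in $R_{i+1}$ from some of its ends to $X_{i+1}$. Form a bipartite multigraph on the paths of the two linkages, with one edge for each common vertex. Paths of the first linkage prefer earlier vertices, and paths of the second prefer later ones. A stable matching is maximal, hence thick.

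For each matched pair, follow the first path up to the matched vertex $z$, and the second path from $z$ on. By stability this gives disjoint paths. Each has an arc entering $z$, as $R_{i-1}\cap R_{i+1}=\emptyset$. Add the parts before these arcs to $R_{i-1}$ and the parts after them to $R_{i+2}$. The resulting blocks are disjoint. Trim all terminal sets to a common thick size and apply (L1) and (L2). For an $A$--$B$ chain, shorten it to length $3\ell-2$ before starting.

(b) Merge the blocks in pairs. By (L3), the $3\ell$ new blocks are $\alpha$-connected with $\alpha\ge k^{-O(\delta)}$. Each cluster will be a triple of these blocks. Put $q=\lceil1/\alpha\rceil$. In the first block of each triple, fix $q$ disjoint sets of $\lfloor w/q\rfloor$ outputs. In the third block, fix $q$ such sets of inputs.

Between consecutive triples we choose $w'=\lfloor\alpha w/(4q)\rfloor$ matching arcs. Their heads must be linkable, inside the next block, to each of its $q$ fixed sets. Their tails must be linkable from each of the $q$ fixed sets of the previous block. This asks for a common independent set of $2q$ gammoids. In each of them, the closure of $j<w'$ independent elements is cut off from the fixed set by $j$ vertices, so it has at most $j/\alpha$ elements. Since $2qw'/\alpha<w$, the greedy algorithm succeeds.

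Now take $j$ chosen inputs and $j$ chosen outputs of a triple. Delete $s_1,s_2,s_3$ vertices from its blocks, where $s_1+s_2+s_3<j$. The inputs still reach $q(j-s_1)$ outputs of the first block, and $q(j-s_3)$ inputs of the third block still reach the outputs. Both numbers exceed $s_2/\alpha$, so a path through the middle block survives.
\end{proof}

\subsection{Minimal linkages}

The next lemma is a standard property of minimal linkages; compare \cite{KK,CILNS,LPZ}.

\begin{lemma}\label{lem:clock}
Let $H\subseteq D$. Let $\PP$ be an $A$--$B$ linkage in $D$ of size $|A|=|B|$ with the fewest arcs outside $H$. Then there is an integer function $\tau$ on $V(H\cup\PP)$ that is nondecreasing along $\PP$ and strictly increasing on the arcs of $\PP$ outside $H$. Moreover, every arc of $H\cup\PP$ from $\{\tau\le i\}$ to $\{\tau>i\}$ starts at the last vertex with $\tau\le i$ of a path of $\PP$.
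\end{lemma}
\begin{proof}
Split each vertex $v$ of $H\cup\PP$ into an arc $v^-v^+$, and reverse all arcs used by $\PP$. No cycle contains a reversed arc outside $H$, since rerouting along it would improve $\PP$. Number the strong components so that no arc increases the number, and let $\tau(v)$ be the number of $v^-$. In the original orientation, only arcs used by $\PP$ increase the number. All assertions follow.
\end{proof}

\subsection{The cut-matching game}

Let $k$ be even. In round $j$, the cut player chooses $I\subseteq[k]$ of size $k/2$. The opponent answers with a doubly stochastic matrix $M_j$ supported on the pairs with exactly one member in $I$. We need a directed, fractional form of the result of Khandekar, Rao and Vazirani \cite{KRV} (see also \cite{Louis}). Their proof applies, and we recall it.

\begin{lemma}\label{lem:game}
The cut player can ensure that after $m=O(\log^2k)$ rounds every entry of $\prod_{j\le m}\frac12(\mathrm{Id}+M_j)$ lies between $0.99/k$ and $1.01/k$.
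\end{lemma}
\begin{proof}
Let $p_x$ be column $x$ of the current product with $1/k$ subtracted from each entry, and let $\psi=\sum\|p_x\|^2$. By convexity, an answer $M$ decreases $\psi$ by at least $\frac14\sum M(x,y)\|p_x-p_y\|^2$. With positive probability, a Gaussian projection gives reals $u_x$ with $\sum u_x=0$, $\sum u_x^2\ge\psi/2$, and $(u_x-u_y)^2=O(\log k)\|p_x-p_y\|^2$ for all $x,y$. Split at the median. Then $\sum M(x,y)(u_x-u_y)^2\ge\sum u_x^2$, so $\psi$ shrinks by a factor $1-\Omega(1/\log k)$.
\end{proof}

Let $R$ be a digraph with $k$-sets $A=\{a_1,\dots,a_k\}$ and $B=\{b_1,\dots,b_k\}$. Obtain $R^+$ by adding a new \emph{return arc} $b_xa_x$ whenever $a_x\ne b_x$. An \emph{$I$-route} consists of walks in $R^+$ from $a_x$ to $b_{\sigma(x)}$, for $x\in[k]$, where the permutation $\sigma$ exchanges $I$ with its complement. It provides an answer in the game. A family $\G$ of paths is \emph{mixing} if it is the union of the routes given as answers to the strategy of Lemma~\ref{lem:game}.

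\begin{lemma}\label{lem:route}
If $\G$ is mixing, then for every $I$ there is an $I$-route that concatenates members of $\G$ through return arcs and uses each member at most four times.
\end{lemma}
\begin{proof}
Regard the members of $\G$ as arcs on $[k]$. Start the random walk of Lemma~\ref{lem:game} with unit mass everywhere; it puts mass $1/2$ on each arc. Rescale its trajectories from $I$ to $[k]\setminus I$ so that each pair of ends carries $2/k$. This flow loads each arc by at most $2$, so an integral flow does too. The opposite direction is the same.
\end{proof}

\section{Splitting a family of paths}\label{sec:split}

The following lemma divides a family of paths into two parts. The paths of one part can be rerouted among themselves. The paths of the other part lie in sets of small boundary. The random labels in the proof are the least-element ranks of Cohen \cite{Cohen}.

\begin{lemma}\label{lem:split}
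Let $\G$ be a family of at most $N$ paths with congestion at most $\Delta$ and union $H$, and let $\PP_1,\dots,\PP_m$ be disjoint subfamilies. Let $h\ge2$, let $K\ge C\Delta hm\log N$ for a large absolute constant $C$, and suppose $N\ge K^{16}$. Then the following exist.
\begin{enumerate}
\item[(i)] Disjoint subfamilies called \emph{bundles}, all of a size $c(N,K,h)\ge N/K^{15}$. They are arranged in \emph{strings} $(O_1,\dots,O_h)$, each inside one $\PP_j$, and every $(\fst(O_i),\lst(O_{i+1}))$ is $N/K^{32}$-linked in $H$.
\item[(ii)] A partition of $V(H)$ in whose parts every subfamily $\G'\subseteq\G$ has a total of $O(hm\log N)(|\G'|+N/K)$ segments.
\end{enumerate}
Call a part \emph{light} if $\G$ has at most $N/K$ segments in it. All but $N/K$ of the unbundled paths in $\bigcup\PP_j$ meet only light parts.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:stable} to $(\fst(\G),\lst(\G))$ with $t=N/K^2$, and set aside the at most $\Delta N/K^2$ paths meeting $S_0$. For subfamilies $X,Y$, write $X\to Y$ if each vertex of $\fst(X)$ reaches each vertex of $\lst(Y)$ in $H-S_0$. Put $d=\lceil N/K^7\rceil$ and $c=\lfloor d^2/(hN)\rfloor$. In each $\PP_j$, choose a maximal collection of strings $O_1\to\dots\to O_h$ of disjoint $c$-sets. Then (i) holds.

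Place the remaining paths of $\PP_j$ on level $0$. While some level contains $d$-sets $X\to Y$, move $Y$ up one level. At most $N/d$ moves start from each level. So a set $X$ used on a positive level shares $d^2/N$ paths with one set $Y$ moved from the level below. If a move started from level $h$, tracing it back would give moves $X_i\to Y_i$, for $0\le i\le h$, with $|Y_{i-1}\cap X_i|\ge d^2/N$. Disjoint $c$-subsets of these intersections would form another string. Hence the process stops with at most $m(h+1)$ \emph{classes} in total, none containing $d$-sets $X\to Y$.

Fix a class $\mathcal Q$. For $v\notin S_0$, let $\mathrm{In}(v)$ consist of the paths of $\mathcal Q$ whose first vertex reaches $v$ in $H-S_0$. Let $\mathrm{Out}(v)$ consist of those whose last vertex is reached from $v$. One of these two sets has size less than $d$. Along any path of $H-S_0$, the first set grows and the second shrinks.

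For $P\in\mathcal Q$, let $\mathrm{In}^*(P)$ be the union of the sets $\mathrm{In}(v)$, $v\in P$, that have size less than $d$. Define $\mathrm{Out}^*(P)$ likewise. Both have size less than $d$. Call a path \emph{popular} if it belongs to more than $dK^2$ of these starred sets. At most $2|\mathcal Q|/K^2$ paths are popular.

Order the unpopular paths at random. If $|\mathrm{Out}(v)|<d$, label $v$ with ``out'' and the first unpopular member of $\mathrm{Out}(v)$, if there is one. Otherwise use ``in'' and $\mathrm{In}(v)$. Suppose an unpopular $P\in\mathcal Q$ passes through $v$. Then the label of $v$ names a path, and that path lies in $\mathrm{Out}^*(P)\cup\mathrm{In}^*(P)$. So the vertices with a given label meet at most $dK^2$ unpopular paths of $\mathcal Q$.

Along a nested sequence of sets, the changes of the first member are bounded by the records of a random permutation. With probability at least $1-N^{-4}$ there are $O(\log N)$ records. So we can fix the orders such that, for every class, the label changes $O(\log N)$ times on every segment of $\G$ in $V(H)\setminus S_0$.

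Partition $V(H)\setminus S_0$ by the labels for all classes, and make the vertices of $S_0$ singleton parts. This gives (ii). In total $\G$ has at most $NK$ segments, so at most $K^2$ parts are not light. They meet at most $K^2\cdot m(h+1)dK^2\le2N/K^2$ unpopular paths of the classes. Together with the popular paths and those set aside, this is fewer than $N/K$ paths.
\end{proof}

Many bundles along the same paths give a chain.

\begin{lemma}\label{lem:sequence}
For each index $t$ of a linear order, let disjoint $c$-subsets (bundles) of an $N$-set be given. Suppose their total size is $M\ge8\ell N$. Let $O\mapsto O^+$ be an injective map on bundles that preserves the index and is undefined on at most a $1/(8\ell)$ fraction of them. Then there are bundles $O_1,\dots,O_\ell$ in its domain, with increasing indices, such that $|O_i^+\cap O_{i+1}|\ge c^2/(8\ell M)$ for $i<\ell$.
\end{lemma}
\begin{proof}
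Fix bijections $O\to O^+$. Consider an incidence $(p,O)$ with $p\in O$, and let $q\in O^+$ be the image of $p$. The \emph{successor} of $(p,O)$ is $(q,O')$, where $O'$ is the next bundle containing $q$ after $O^+$, provided that $|O^+\cap O'|\ge c^2/(8\ell M)$. This map is injective. It is undefined on at most
\[\frac M{8\ell}+N+\Bigl(\frac Mc\Bigr)^2\frac{c^2}{8\ell M}\le\frac M{\ell+1}\]
incidences. So some incidence has $\ell$ consecutive successors.
\end{proof}

We apply the lemma in the following situation. The vertices are partitioned into linearly ordered \emph{slabs}. The elements are $A$--$B$ paths of small congestion that visit the slabs in order. Each index is a slab, and within it the first vertices of $O$ are thickly linked to the last vertices of $O^+$.

Put $E_0=O_1$, $E_i=O_i^+\cap O_{i+1}$ and $E_\ell=O_\ell^+$, and suppose these sets are thick. Let $R_i$ consist of the slab of $O_i$ and the subpaths of $E_i$ leading from it to the slab of $O_{i+1}$. Add the initial subpaths of $E_0$ to $R_1$ and the final subpaths of $E_\ell$ to $R_\ell$. By (L1) and (L2), this is an $A$--$B$ chain of length $\ell$. Thick subfamilies of the $E_i$ serve equally well.

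\section{Long chains or small cells}\label{sec:cells}

In this section $k$ is even, $A$ and $B$ are $k$-sets, $(A,B)$ is $\alpha$-connected in $R$, and $1/\alpha$ and $\ell$ are small. Our aim is the following dichotomy.

\begin{lemma}\label{lem:cells}
Either $R$ has an $A$--$B$ chain of length $\ell$, or $R^+$ has a mixing family $\G$ of small congestion with the following property. Its vertices can be partitioned into \emph{cells} so that $\G$ has at most $k^{1-\delta}$ segments in each cell and $\lesssim k$ segments in total.
\end{lemma}

Assume that there is no such chain.

\paragraph{An almost acyclic subgraph.}
Let $\back(H)$ be the least $b$ for which $V(H)$ has a linear order in which at most $b$ arcs go backwards across each cut. It is the maximum of $\back$ over the strong components of $H$. Put $c_0=\lceil k^{1-62\delta}\rceil$.

\begin{claim}\label{cl:acyclic}
There is a mixing family of paths of $R$, of small congestion, whose union $G$ has an arc set $Z$ with $|Z|\lesssim k$ and $\back(G-Z)\lesssim c_0$.
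\end{claim}
\begin{proof}
We can always link an $\alpha$ fraction of the terminals that are still unserved. So each round of the game can be answered with $O(\alpha^{-1}\log k)$ linkages. For its sets of ends, choose each new linkage $\PP$ as in Lemma~\ref{lem:clock}, with $H$ the union of all earlier linkages. The number of linkages is small, and so are the degrees. It therefore suffices to show that adding $\PP$ increases $|Z|$ by $\lesssim k$ and $\back(G-Z)$ by $\lesssim c_0$.

Let $G=H\cup\PP$. For an interval $J$ of values of $\tau$, let $G_J$ be the subgraph induced by $\tau^{-1}(J)$. Apply Lemma~\ref{lem:stable} with $t=c_0$ to the first and last vertices of the segments of $\PP$ in $G_J$, obtaining $S_J$. A \emph{bundle of $J$} is a set of $c_0$ paths such that each of their first vertices in $G_J$ reaches each of their last vertices in $G_J-S_J$. These first and last vertices are thickly linked. Fix a maximal collection of disjoint bundles for each $J$. At most $c_0$ paths meet $S_J$, so every strong component of $G_J-S_J$ meets fewer than $2c_0$ unbundled paths.

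By Lemma~\ref{lem:sequence} with $O^+=O$, any collection of disjoint intervals has fewer than $8\ell k/c_0$ bundles in total. Repeatedly remove the shortest initial interval that has a bundle, and split off its last value. This partitions the range of $\tau$ into $O(\ell k/c_0)$ intervals, each of which is a single value or has no bundle. Make them the leaves of a binary tree of intervals of depth $O(\log k)$.

For each interval $J$ of the tree, add to $Z$ all arcs incident with $S_J$. If $J$ is not a leaf, also add, for each bundled path of $J$, the arcs leaving its last vertex in the lower child. Intervals of equal depth are disjoint, so we add $\lesssim k$ arcs.

Let $b$ be the old value of $\back$. A single value of $\tau$ spans only arcs of $H$, so $\back(G_J-Z)\le b$ for such a leaf. For a leaf without bundles, order each strong component of $G_J-Z$ by decreasing $\tau$, breaking ties by the old order. Consider a cut at value $i$. A backward arc across it either has both ends at value $i$, or it leaves $\{\tau\le i-1\}$ or $\{\tau\le i\}$. By Lemma~\ref{lem:clock}, arcs of the latter kind have at most $4c_0$ tails.

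For an inner interval $J$, order each strong component of $G_J-Z$ with the upper child first. The arcs from the lower child to the upper child have at most $2c_0$ tails, all on unbundled paths. Thus each level of the tree increases the bound by $\lesssim c_0$.
\end{proof}

Fix $G$, $Z$ and an order witnessing the claim. Let $G^+$ and $Z^+$ be obtained by adding all return arcs.

\paragraph{Cheapest routes.}
Play the game again, now in $G^+$. By Lemma~\ref{lem:route}, each half of a route can be realized with congestion at most a small integer $\Delta$. We choose instead an integral flow of congestion at most $2\Delta$ and of minimum cost, where arcs of $Z^+$ cost $1$ and all others cost $0$. Let $F_1,\dots,F_m$ be the path families obtained, two per round, and let $\G$ be their union. This is the mixing family of Lemma~\ref{lem:cells}.

\begin{claim}\label{cl:potential}
There are integer functions $\pi_j$ on $V(G)$ such that $\pi_j$ is nondecreasing along $F_j$ and strictly increasing on the arcs of $F_j$ in $Z^+$. Each $\pi_j$ changes $\lesssim k$ times along all the paths of $\G$ together.
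\end{claim}
\begin{proof}
Split the vertices into arcs $v^-v^+$, and take optimal integer potentials $\pi$ for the flow problem of $F_j$. Then $\pi(v^-)-\pi(u^+)\le\mathrm{cost}(uv)$, with equality on used arcs. Also $\pi(v^+)\ge\pi(v^-)$ at used vertices, and $y_v=\max(0,\pi(v^+)-\pi(v^-))$ is positive only at saturated vertices.

Sum the potential differences along the optimal flow and along a flow of congestion $\Delta$. The two sums are equal, so $2\Delta\sum y_v\le\Delta|Z^+|+\Delta\sum y_v$. Hence $\sum y_v\le|Z^+|$.

Put $\pi_j(v)=\pi(v^-)$. An arc $uv$ increases $\pi_j$ by at most $\mathrm{cost}(uv)+y_u$. Closed up by return arcs, $\G$ is a circulation of small congestion. Its total increase is therefore $\lesssim k$, and this equals its total decrease.
\end{proof}

Discard the vertices not on $\G$, and let $N(Y)$ be the number of segments of $\G$ in $Y$. Partition the vertices into \emph{regions} by the value of $(\pi_1,\dots,\pi_m)$. Then $\sum N(Y)\lesssim k$ over the regions, and no segment in a region uses an arc of $Z^+$. Cutting the paths of $F_j$ at their return arcs gives $A$--$B$ paths of $R$, which we call \emph{carriers}.

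\paragraph{Subdividing a region.}
Fix $0<\delta'\le\delta$ and put $L=k^{\delta'}$.

\begin{claim}\label{cl:step}
Let $Y$ be a subset of a region with $k^{1-\delta}<N:=N(Y)\lesssim k$. Then $Y$ can be partitioned into cells and $\lesssim L$ other sets $Y'$. Each cell has at most $k^{1-\delta}$ segments, the cells have $\lesssim LN$ segments in total, and $N(Y')\lesssim N/L$ for each $Y'$.
\end{claim}
\begin{proof}
Let $J$ be an interval of the order. The segments in $Y$ cross the two cuts bounding $J$ backwards $\lesssim c_0$ times, so $N(Y\cap J)\le2N$. Call a segment in $Y\cap J$ \emph{transversal} if the segment in $Y$ containing it starts before $J$, ends after $J$, and crosses neither cut backwards. Apply Lemma~\ref{lem:split} to all segments in $Y\cap J$, with the bound $2N$, $h=8\ell$ and $K=k^{2\delta}$. Let $\PP_j$ consist of the transversal segments of $F_j$.

Call $J$ \emph{full} if at least $N/L$ segments are bundled, or if $J$ contains at least $N/L$ ends of segments in $Y$. Cut the order greedily into shortest full intervals and a remainder that is not full.

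Suppose there are more than $(8\ell m+2)L$ full intervals. Then some $F_j$ has at least $8\ell N$ bundled segments in them. Select strings of $F_j$ of total size between $8\ell N$ and $10\ell N$. Apply Lemma~\ref{lem:sequence} to the segments in $Y$, with $O^+$ the next bundle of the string. We obtain $\ell$ intervals, and sets $E_i$ of size $\gtrsim k^{1-61\delta}$.

Form slabs by ordering the vertices by $\pi_j$ and subdividing the level set containing $Y$ at the $2\ell$ cuts bounding these intervals. Inside this level set the carriers of $F_j$ avoid $Z^+$, so they cross these cuts backwards $\lesssim c_0$ times. There a carrier crosses a cut forwards at most once more than backwards. So the carriers with a backward crossing account for $\lesssim c_0$ members of each $E_i$. The other members of $E_i$ lie on distinct carriers that visit the slabs in order. As explained after Lemma~\ref{lem:sequence}, they give an $A$--$B$ chain of length $\ell$, a contradiction.

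So there are $\lesssim L$ intervals. Make the last vertex of each full interval a cell. Each remaining interval $J$ is not full. Its light parts have at most $2N/K\le k^{1-\delta}$ segments each and $\lesssim N$ in total; we make them cells. Let $Y'$ be the union of its other parts. It meets only bundled segments, non-transversal segments, and $2N/K$ exceptional ones. These number $O(N/L)$, so $N(Y')\lesssim N/L$ by Lemma~\ref{lem:split}(ii).
\end{proof}

Apply the claim recursively to all regions. The depth is bounded in terms of $\delta'$, and each level multiplies the total number of segments in unfinished sets by a small factor. So the cells have $\lesssim k^{1+\delta'}$ segments in total. Letting $\delta'\to0$ slowly proves Lemma~\ref{lem:cells}.\qed

\section{Cyclic chains from small cells}\label{sec:round}

\begin{lemma}\label{lem:shallow}
In the second outcome of Lemma~\ref{lem:cells}, $R^+$ contains a cyclic chain of any prescribed small length $\ell\ge3$.
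\end{lemma}

In this section $G$ is the union of $\G$ and the return arcs, and $N(Y)$ counts the segments of $\G$ in $Y$. Let $\partial Y$ be the set of vertices of $Y$ with a neighbour outside $Y$ in $G$. Then $|\partial Y|\le2N(Y)$.

\paragraph{Rounding a flow.}
We first show how to make a flow sparse without concentrating it too much. The loss must be polynomial, not exponential, in the length of its paths.

Consider an acyclic network whose source--sink paths have at most $T$ vertices. Give each such path the weight $g$ equal to the product of given nonnegative arc weights, and let $M$ be the total weight. For a vertex or subpath $x$, let $g(x)$ be the weight of the paths through $x$. Give each inner vertex $u$ a threshold $t_u\in(0,t]$, and put $\Sigma=\sum t_u$.

\begin{lemma}\label{lem:round}
For $0<\eta<1$ there is a random weighting $\tilde g$ of the paths with $\mathbb E\tilde g=g$ and the following properties.
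\begin{enumerate}
\item[(i)] $\Pr[\tilde g(u)>0]\le g(u)/t_u$ for each inner vertex $u$.
\item[(ii)] For each set $\Gamma$ of paths, $\operatorname{Var}\tilde g(\Gamma)\le Ttg(\Gamma)$ and $\Pr[\tilde g(\Gamma)\le g(\Gamma)/4]\le e^{-g(\Gamma)/(4Tt)}$.
\item[(iii)] After discarding paths of expected weight at most $\eta M$, every subpath $x$ with one or two arcs has $\tilde g(x)\le\Lambda g(x)$, where $\Lambda=(2T(1+\Sigma/M)/\eta)^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Process the inner vertices in order of nonincreasing threshold. Let $z$ be the current weight through $u$. If $0<z<t_u$, then with probability $z/t_u$ we \emph{raise} $u$ and put $w_u=t_u/z$, and otherwise we put $w_u=0$. In all other cases put $w_u=1$. Multiply the weights of all paths through $u$ by $w_u$. Each $w_u$ has conditional mean $1$, so the weights are martingales. After this step the weight through $u$ is $0$ or at least $t_u$, which gives (i).

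The step at $u$ adds conditional variance at most $t_u$ times the current weight of $\Gamma$ through $u$. Summing over $u$ gives the variance bound.

For the tail bound, put $s_r=(1-\frac1{2T})^r/(Tt)$. Let $\Psi$ be the sum over $\Gamma$ of the current weight of each path times $s_r$, where $r$ is its number of unprocessed inner vertices. After a random step at $u$, the paths through $u$ contribute at most $1/T$ to $\Psi$. Since $e^{-z}\le1-(1-\frac1{2T})z$ on $[0,1/T]$, the process $e^{-\Psi}$ is a supermartingale. As $s_T\ge s_0/2$, we get $\mathbb Ee^{-s_0\tilde g(\Gamma)}\le e^{-s_0g(\Gamma)/2}$. Markov's inequality completes (ii).

For (iii), let $\alpha_u$ be the $g$-average, over the paths through $u$, of the product of the multipliers before $u$. Define $\beta_u$ in the same way with the multipliers after $u$. By the product form of $g$,
\[\tilde g(u)=g(u)\alpha_uw_u\beta_u,\qquad \mathbb E[\alpha_uw_u]=\mathbb E[w_u\beta_u]=1.\]
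All thresholds processed after $u$ are at most $t_u$. So the variance bound, applied after $u$ is raised, gives
\begin{equation}\label{eq:second}
\mathbb E[\tilde g(u)^2;\ u\text{ is raised}]\le(T+1)t_ug(u).
\end{equation}

Call $u$ \emph{bad} if it is raised and $\max(w_u,\alpha_uw_u,w_u\beta_u)>\Lambda_0$. Discard all paths through bad vertices. The event $w_u>\Lambda_0$ contributes at most $t_u/\Lambda_0$ to $\mathbb E\tilde g(u)$. Put $\xi=\eta/(8T)$, and split the event that $u$ is raised and $\alpha_uw_u>\Lambda_0$ into three cases.
\begin{itemize}
\item The case $\beta_u\le\xi$ contributes at most $\xi g(u)$.
\item The vertices with $g(u)\le\xi t_uM/\Sigma$ contribute at most $\xi M$ in total.
\item Otherwise $\tilde g(u)\ge\Lambda_0\xi^2t_uM/\Sigma$. By \eqref{eq:second}, this contributes at most $(T+1)g(u)\Sigma/(\Lambda_0\xi^2M)$.
\end{itemize}
The event $w_u\beta_u>\Lambda_0$ is symmetric. Since $\sum g(u)\le TM$, a polynomially large $\Lambda_0$ makes the expected discarded weight at most $\eta M$.

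Finally, let $x$ be a two-arc subpath with middle vertex $u$. Group the surviving prefixes by their last raised vertex $v$ before $u$, if there is one. The multipliers between $v$ and $u$ are at most $1$. Those up to and including $v$ average to $\alpha_vw_v\le\Lambda_0$. The same holds for suffixes, and $w_u\le\Lambda_0$. Hence $\tilde g(x)\le\Lambda_0^3g(x)$. Single arcs are treated in the same way.
\end{proof}

\paragraph{Nodes.}
Next we replace a route by a network of linked pairs. Each pair lies in a set whose boundary is comparable to the size of the pair.

\begin{claim}\label{cl:nodes}
For every $I$ there is an $I$-route in $G$, cut into $\lesssim k$ paths called \emph{pieces}, which have small congestion. There is also a collection of \emph{nodes} $u=(A_u,B_u)$ with the following properties.
\begin{enumerate}
\item[(i)] The sets $A_u$ partition the pieces, and so do the sets $B_u$. We have $|u|:=|A_u|=|B_u|\le4k^{1-\delta}$. The pieces of a node all come from walks starting in $I$, or all from walks starting outside $I$.
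\item[(ii)] Apart from \emph{dead} nodes of total size $o(k/\log^2k)$, each node has a \emph{domain} $Y_u$ with $|\partial Y_u|\lesssim|u|$. The pair $(\fst(A_u),\lst(B_u))$ is $s_u$-linked in $G[Y_u]$, where $s_u\gtrsim|u|$.
\item[(iii)] The live nodes can be coloured with a small number of colours so that nodes of equal colour have disjoint domains.
\end{enumerate}
\end{claim}
\begin{proof}
Take the route of Lemma~\ref{lem:route}, and cut the members of $\G$ in it into their segments in the cells. Fix an integer $r$ and put $K=k^{1/r}$. We process sets recursively, starting with the cells at depth $0$. Let $N_i$ be the sum of $N(Y)$ over the sets at depth $i$, and put $h_i=2+\lceil N_i\log^3k/k\rceil$.

Let $Y$ have depth $i$. If $4N(Y)<K^{16}$, make each current piece $P$ in $Y$ a node $(\{P\},\{P\})$ with domain $Y$. Otherwise apply Lemma~\ref{lem:split}, with $h=h_i$, to four copies of the segments in $Y$. Let $\PP_1$ and $\PP_2$ be the current pieces in $Y$ of the two halves of the route. Each string gives nodes $(O_j,O_{j+1})$ with domain $Y$, and one dead node $(O_h,O_1)$. Each exceptional piece becomes a dead node of size one. All other pieces are cut into their segments in the light parts, and we recurse on those parts.

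The depth is at most $r$, and $N_{i+1}=O(h_iN_i\log k)$. So for fixed $r$, all $N_i/k$ and $h_i$ are small, and Lemma~\ref{lem:split} applies. The dead nodes at each depth have total size $O(k/\log^3k)$. Each set is the domain of at most $K^{16}$ nodes, and sets of equal depth are disjoint. Thus the claim holds with losses $rK^{O(1)}$. Now let $r\to\infty$ slowly.
\end{proof}

The nodes define a random walk. On arriving at a piece of $A_u$, choose a uniformly random piece of $B_u$, and continue to the piece that follows it on the route. Such a pair in $A_u\times B_u$ is a \emph{passage} of $u$. Insert between the walks of the route a \emph{terminal} node of size one for each $x\in[k]$, with the trivial piece $a_x$ and domain $\{a_x\}$.

The transition matrix on pieces is doubly stochastic. Hence so is the matrix of transitions from one terminal to the next, and by (i) it is a legal answer in the game. If one walk starts at each terminal and stops at the next terminal, each piece is entered at most once in expectation.

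Play the game a third time with these answers. A \emph{run} starts at a uniform terminal and goes through all rounds, skipping each with probability $1/2$. By Lemma~\ref{lem:game}, each pair of start and end has probability $(1\pm0.01)/k^2$. A \emph{station} is a node together with a round and a step number. The stations visited form a Markov chain, and each passage at a station of $u$ has probability at most $1/(k|u|)$.

A run is \emph{spoiled} if it visits a dead node or takes more than $T_0$ steps in some round. For a suitable small $T_0$, this has probability $o(1)$.

\paragraph{Hubs.}
We will route between nodes that are at least as large, up to a factor two, as all nodes on the way.

Let $b_0$ be the least integer such that, with probability at least $0.999$, a run is unspoiled and visits only nodes of size at most $b_0$. Call such a run \emph{tame}. Call a terminal \emph{good} if a run is tame with probability at least $0.9$ both when conditioned to start there and when conditioned to end there. At least $0.98k$ terminals are good.

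Let $p(x,y)\le1.01/k$ be the probability that a run from $x$ is tame and ends at $y$. For $a,a'\le c$ we have $aa'\ge c(a+a')-c^2$. Hence, for good $x$ and $y$,
\begin{equation}\label{eq:two}
0.7\le k\sum_zp(x,z)p(z,y)\le1.01.
\end{equation}

Consider three consecutive runs. By the minimality of $b_0$, the following happens with probability $\Omega(1)$: all three are unspoiled, the middle one visits a node of size at least $b_0$, and the first and last terminals are good. In that event, mark a largest node visited. By the pigeonhole principle we may fix its run, round, step and colour, and a range $[b,2b)$ for its size, keeping probability $\gtrsim1$. Note that $b_0<2b$.

For a station $h$ of this type, let $p^-(h)\le2b/k$ be the probability of starting at a good terminal and reaching $h$. Let $p^+(h)$ be the conditional probability of continuing from $h$ to a good final terminal. In both we count only unspoiled trajectories through nodes of size less than $2b$. Then $\sum_hp^-(h)p^+(h)\gtrsim1$, and the sum has $\lesssim k/b$ terms. So there is a set $\HH$ of these stations, the \emph{hubs}, with
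\[k/b\lesssim|\HH|\lesssim k/b,\qquad p^-(h)\gtrsim b/k,\qquad p^+(h)\gtrsim1.\]
The hubs have disjoint domains, and $|\HH|\gtrsim k^\delta$.

Form an acyclic network with three stages, each with its own copies of the stations. The first stage carries the trajectories counted by $p^+$, the second carries two tame runs, and the third carries the trajectories counted by $p^-$. Its paths have a small number $T$ of vertices. For hubs $h,h'$, let $g_{hh'}$ give a path from $h$ to $h'$ the product of the three probabilities, multiplied by $k/(p^+(h)p^-(h'))$. By \eqref{eq:two}, the total weight of $g_{hh'}$ lies in $[0.7,1.01]$.

Average $g_{hh'}$ over independent uniform $h,h'\in\HH$. Since $1/|\HH|\lesssim p^-(h)$ and $p^+(h)\gtrsim1$, the weights of the first and third stages are $\lesssim$ their probabilities in three consecutive runs. In particular, each terminal between two stages has weight $\lesssim1/k$, so the same bound holds for the middle stage. Therefore
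\begin{equation}\label{eq:avg}
\text{a passage of $u$ has average weight}\ \lesssim\frac1{k|u|},\qquad
\text{an initial or final piece has average weight}\ \lesssim\frac1k.
\end{equation}

\paragraph{Sampling disjoint subgraphs.}
Choose $\theta>0$ with $1/\theta$ small and $\theta T\ell^2=o(1)$. Then choose $\lambda>0$ with $1/\lambda$ small but eventually larger than every fixed power of the small quantities introduced so far. Until the end of Claim~\ref{cl:blocked}, the factors hidden by $\lesssim$ do not depend on $\lambda$. Put $n=\lfloor\lambda|\HH|\rfloor$ and $M=nb$. Then $n\to\infty$ and $\lambda k\lesssim M\lesssim\lambda k$.

Choose disjoint $n$-sets $\HH_1,\dots,\HH_{2\ell}\subseteq\HH$ uniformly at random, with cyclic indices. For $j=i\pm1$, put
\[g^{ij}=\frac bn\sum_{h\in\HH_i,\ h'\in\HH_j}g_{hh'}.\]
This weighting has product form, and each of its sources and sinks has weight between $0.7b$ and $1.01b$. Apply Lemma~\ref{lem:round} independently to each $g^{ij}$, with $t_u=\theta|u|\le2\theta b$ and $\eta=1/(\ell\log k)$. With probability $1-o(1)$, all the resulting flows $\tilde g^{ij}$ satisfy:
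\begin{enumerate}
\item[(F1)] the weights of the sources and sinks differ from those in $g^{ij}$ by $o(M)$ in total;
\item[(F2)] any $n/100$ sources send weight at least $10^{-5}M$ to any $n/100$ sinks;
\item[(F3)] the discarded weight is $o(M)$.
\end{enumerate}
Here (F1) follows from the variance bound. For (F2), there are at most $4^n$ pairs of sets, and each fails with probability $e^{-\Omega(n/(T\theta))}$.

Let $D_i$ be the union of the domains of $\HH_i\cup\HH_{i+1}$. Let $W_i$ be the union of $D_i$ and the domains of the nodes used by $\tilde g^{i,i+1}$ or $\tilde g^{i+1,i}$. Let $X_i$ be the union of the $W_j$ with $j\notin\{i-1,i,i+1\}$, and put
\[V_i=D_i\cup(W_i\setminus X_i).\]
Only consecutive sets $V_i$ can intersect.

Fix $i$. For a live node $u$, let $\varphi$ refer to $(\fst(A_u),\lst(B_u))$ in $G[Y_u]$. Choose $S_u\supseteq\partial X_i\cap Y_u$ maximizing $\varphi(S_u)-2|S_u|/s_u$. As $\varphi(S_u)\le|S_u|/s_u$, we have $|S_u|\le2|\partial X_i\cap Y_u|$. Hence, for every $S\subseteq Y_u$,
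\begin{equation}\label{eq:damage}
\varphi(S_u)\le2|\partial X_i\cap Y_u|/s_u,\qquad\varphi(S_u\cup S)\le\varphi(S_u)+2|S|/s_u.
\end{equation}
Call a passage of $u$ \emph{blocked} if its first vertex lies in $X_i$, or if $S_u$ separates its first vertex from its last in $G[Y_u]$. For an unblocked passage, every path between these two vertices in $G[Y_u]-S_u$ avoids $X_i$.

\begin{claim}\label{cl:blocked}
With probability $1-o(1)$, for every $i$, the paths of $\tilde g^{i,i+1}$ and $\tilde g^{i+1,i}$ with a blocked passage have weight $o(M)$.
\end{claim}
\begin{proof}
By \eqref{eq:avg} and Lemma~\ref{lem:round}(i), each node contributes its domain to $X_i$ with probability $\lesssim\lambda$. Each vertex lies in a small number of domains. So each vertex lies in $X_i$ with probability $\lesssim\lambda$, and $\mathbb E|\partial X_i|\lesssim\lambda k$. Let $z_u$ be the number of blocked passages of $u$. By \eqref{eq:damage}, $\mathbb E\sum_uz_u/|u|\lesssim\lambda k$.

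Condition on the hub sets and roundings that determine $X_i$. The sets $\HH_i,\HH_{i+1}$ remain uniform among at least half of the hubs, and their roundings are unbiased. By \eqref{eq:avg}, each passage of $u$ then has expected weight $\lesssim\lambda/|u|$. So the expected blocked weight is $\lesssim\lambda^2k$, which is $o(M/\ell)$ by the choice of $\lambda$.
\end{proof}

Fix an outcome satisfying (F1)--(F3) and Claim~\ref{cl:blocked}, and remove the discarded paths. From now on, $\lesssim$ may depend on $\lambda$. The factor $\Lambda$ is small. So by \eqref{eq:avg}, a passage of $u$ carries weight $\lesssim1/|u|$, and an initial or final piece carries weight $\lesssim1$.

\paragraph{The sampled subgraphs form a chain.}
Each path of a flow starts at the last vertex of a piece of its source and ends at the first vertex of a piece of its sink. Let $\nu_i$ be the distribution of the starting vertex under $\tilde g^{i,i+1}$. Put $R_i=G[V_i\cup V_{i+1}]$.

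\begin{claim}\label{cl:spread}
There is $s\gtrsim k$ such that the following holds whenever $|S|\le s$ and $U$ is closed in $R_i-S$. If $\nu_i(U)\ge0.1$, then $\nu_i(U)\ge0.9$ and $\nu_{i+2}(U)\ge0.9$.
\end{claim}
\begin{proof}
Consider the flows $\tilde g^{i,i+1}$, $\tilde g^{i+1,i}$ and $\tilde g^{i+1,i+2}$. By \eqref{eq:damage}, the unblocked passages separated by $S_u\cup S$ carry total weight $\lesssim|S|$. So do the paths with an end in $S$. For a suitable $s\gtrsim k$, therefore, all but $o(M)$ of the weight is realized by walks in $R_i-S$. Thus all but $o(M)$ of the weight that starts in $U$ also ends in $U$.

The domains of the hubs in $\HH_i\cup\HH_{i+1}\cup\HH_{i+2}$ are disjoint and lie in $R_i$. For such a hub $h$, let $x_h$ count the members of $\fst(A_h)$ in $U$, and let $y_h$ count the members of $\lst(B_h)$ outside $U$. Then $x_hy_h\lesssim b|S\cap Y_h|$. By Cauchy--Schwarz, $\sum_h\min(x_h,y_h)\lesssim\sqrt{M|S|}$.

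Call $h$ \emph{wet} if weight at least $10^{-7}b$ ends at it in $U$. Each initial or final piece carries weight $\lesssim1$. After decreasing $s$ by a small factor, the last bound and (F1) show that only $o(M)$ of the weight leaving wet hubs starts outside $U$.

If $\nu_i(U)\ge0.1$, then weight at least $0.05M$ of $\tilde g^{i,i+1}$ ends in $U$. By (F1), at least $n/100$ hubs of $\HH_{i+1}$ are wet. By (F2), fewer than $n/100$ hubs of $\HH_i$, and fewer than $n/100$ of $\HH_{i+2}$, are not wet. Another use of (F1) gives the claim.
\end{proof}

Let $|S|\le s$. Add the strong components of $R_i-S$ one at a time so that their union stays closed. Its $\nu_i$-measure jumps from below $0.1$ to at least $0.9$. So one component has $\nu_i$-measure at least $0.8$, and it reaches a set of $\nu_{i+2}$-measure at least $0.9$.

Apply this to the set $S_0$ of Lemma~\ref{lem:stable}, with $t=s$. We obtain sets $A_i,B_i$ with $\nu_i(A_i)\ge0.8$ and $\nu_{i+2}(B_i)\ge0.9$, on which the conditioned distributions are $\Omega(s)$-linked in $R_i$. For even $i$, condition $\nu_i$ on $A_i\cap B_{i-2}$. With these distributions, $R_2,R_4,\dots,R_{2\ell}$ form a cyclic chain. This proves Lemma~\ref{lem:shallow}.\qed

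\section{Closing the cycle}\label{sec:close}

A chain between terminals of a well-linked set has a return linkage, but that linkage may meet the chain everywhere. We give up the length of the chain to obtain a clean return. The length is then regained by a second use of Lemma~\ref{lem:cells}.

\begin{lemma}\label{lem:sides}
Let $X$ be a well-linked $k$-set in $D$, and suppose there is an $X$--$X$ chain of length $\lceil\log^2k\rceil$. Then there are $U\subseteq V(D)$, sets $A,B\subseteq U$ of equal thick size, and $\alpha\ge k^{-O(\delta)}$ such that:
\begin{enumerate}
\item[(i)] $(A,B)$ is $\alpha$-connected in $D[U]$;
\item[(ii)] for all $A'\subseteq A$ and $B'\subseteq B$, there are at least $\alpha\min(|A'|,|B'|)$ walks from $B'$ to $A'$ with distinct starts and distinct ends, whose interiors are disjoint nonempty paths outside $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the strict chain of Lemma~\ref{lem:tidy}(a). List its first input set and all its output sets as $X_{-n},\dots,X_n$, merging two blocks if parity requires it. Here $n=\Omega(\log^2k)$. These are $w$-sets, and consecutive ones are $s$-linked in $H$ for a thick $s\le w$. There is no path from $X_1$ to $X_{-1}$ in $H$. We repeatedly use the following fact and its version with all arcs reversed.
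\begin{quote}
$(*)$ If $|S|\le s/100$, a closed set of $H-S$ that contains a quarter of $X_i$ contains at least $0.96w$ vertices of each later $X_j$.
\end{quote}

Put $q=\lfloor s/10^4\rfloor$. Link $q$ vertices of $X_n$ to $q$ vertices of $X_{-n}$ as in Lemma~\ref{lem:clock}, and let $G$ be the union of this linkage with $H$. Let $\kappa_r$ be the least size of a separator in $G$ between a subset of $X_r$ and a subset of $X_{-r}$, both of size at least $w/2$.

We first show that $\kappa_1\le2q$. Let $t$ be a median of $\tau$ on $X_0$. After deleting at most $2q$ vertices, no arc leaves $\{\tau\le t\}$ or enters $\{\tau\ge t\}$. By $(*)$, the first set retains most of $X_1$ and the second retains most of $X_{-1}$. A path between these two subsets would have $\tau=t$ throughout. It would then lie in $H$, which is impossible.

By $(*)$, the sequence $\kappa_r$ is nonincreasing. Also $\kappa_{n-1}\ge qs/(8w)$. Indeed, after fewer deletions, any half of $X_{n-1}$ reaches all but $q/4$ vertices of $X_n$. The symmetric statement holds at $X_{-n}$, and at most $q/8$ paths of the linkage are destroyed. Since $n/\log k\to\infty$, there is $r\le n-6$ with $\kappa_{r+5}\ge0.9\kappa_r$, and $\kappa_r$ is thick.

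Let $S$ be a separator of size $\kappa_r$ as in its definition. In $G-S$, let $U$ be the set reachable from the chosen subset of $X_r$, and let $W$ be the set that reaches the chosen subset of $X_{-r}$. The sets $U$, $S$ and $W$ are disjoint.

Delete any further $s/1000$ vertices. By averaging, some vertex of $X_{r+2}$ is still reached from $0.9w$ vertices of $X_{r+1}\cap U$ and still reaches $0.9w$ vertices of $X_{r+3}$. All these paths stay in $U$. By Lemma~\ref{lem:stable}, two subsets of $X_{r+1}$ and $X_{r+3}$ of size at least $0.9w$ are $\Omega(s)$-linked in $D[U]$. The same holds for $X_{r+3}$ and $X_{r+5}$. By (L1) and (L3), there are $\lceil w/2\rceil$-sets $X'_j\subseteq X_j$ such that $(X'_{r+1},X'_{r+5})$ is $\alpha'$-connected in $D[U]$, with $\alpha'=\Omega(s/w)$. Symmetrically, $(X'_{-r-5},X'_{-r-1})$ is $\alpha'$-connected in $D[W]$.

By $(*)$ and Menger's theorem, $H-S$ has $2q$ disjoint paths from $X'_{-r-1}$ to $X'_{r+1}$. Each enters $U$ once and stays there. In $G$ there are at least $0.9\kappa_r$ disjoint paths from $X'_{r+5}$ to $X'_{-r-5}$. All of them meet $S$, so at least $0.8\kappa_r$ meet it exactly once. Such a path leaves $U$ once and never returns.

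Keep $\lceil0.8\kappa_r\rceil$ paths of each kind. Let $A$ be the first vertices in $U$ of the entering paths, and $B$ the last vertices in $U$ of the leaving paths. Prolonging both sides of an $\alpha'$-connected pair along linkages leaves it $\alpha'/2$-connected: a separator of size $z$ between two $j$-sets satisfies $z\ge\alpha'(j-z)$. Applying this inside $U$ gives (i), and applying it outside $U$ gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem fails for some $\varepsilon$. Decreasing $\varepsilon$ if necessary, we obtain a sequence of digraphs $D$ with well-linked sets $X$ of even size $k\to\infty$, and small lengths $\ell\ge2$, such that $D$ has no cycle of well-linked sets of length $\ell$ and width at least $k^{1-\varepsilon}$. By Lemma~\ref{lem:tidy}, for every fixed $\delta$ close enough to $0$, $D$ has no cyclic chain of length $18\ell$ and no cyclic strict chain of length $6\ell$.

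Apply Lemma~\ref{lem:cells} with $R=D$, $A=B=X$, $a_x=b_x$ and length $\lceil\log^2k\rceil$. Here $R^+=D$, so Lemma~\ref{lem:shallow} excludes the second outcome. Hence Lemma~\ref{lem:sides} applies. Letting $\delta\to0$ slowly, we get $U,A,B$ as in that lemma, with $|A|=|B|=k^{1-o(1)}$ and $1/\alpha$ small.

Use (ii) to select an even number $k'=k^{1-o(1)}$ of walks from $b_x\in B$ to $a_x\in A$. Fix $\delta$ again, and apply Lemma~\ref{lem:cells} to $R=D[U]$ with these terminals and length $18\ell$.

In the second outcome, Lemma~\ref{lem:shallow} gives a cyclic chain of length $18\ell$ in $R^+$. Replacing the return arcs by the selected walks gives such a chain in $D$.

In the first outcome, Lemma~\ref{lem:tidy}(a) gives a strict $A$--$B$ chain of length $6\ell$ in $D[U]$. By (ii), a thick family of walks leads from its last output set to its first input set through the outside of $U$. Add these walks, without their last vertices, to the last block, and trim all terminal sets to a common size. This gives a cyclic strict chain of length $6\ell$. Both outcomes are contradictions.
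\end{proof}

\section{Brambles and subdivisions of congestion two}\label{sec:apps}

As in \cite{HKPS}, each cluster carries one fixed linkage and one linkage from the cut-matching game. We first show that this routes arbitrary pairings.

\begin{lemma}\label{lem:crossbar}
Take $C\log^2w$ consecutive clusters of width $w$, for a large constant $C$. There is $n=\Omega(w/\log^3w)$ such that any $n$ inputs of the first cluster can be joined to any $n$ outputs of the last, in any prescribed pairing, by paths of congestion at most two.
\end{lemma}
\begin{proof}
Assume that $w$ is even. Let $q=\Theta(\log^3w)$ be a sufficiently large power of two, and let $n=\lfloor w/q\rfloor$. In each of the first $\log_2q$ clusters, link the current set of inputs to two disjoint sets of outputs of the same size. Each of the $n$ inputs thus obtains a private group of $q$ descendants. Any choice of one descendant per input is routed with congestion two. Treat the outputs symmetrically.

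In the middle clusters, fix $w$ disjoint \emph{wires} and play the game on them twice in succession. Each round uses two clusters. In the first we link the wires of $I$ to the other wires, and in the second we link the other wires to $I$. This gives a layered digraph with $O(\log^2w)$ layers of $w$ vertices. Each of its arcs either follows a wire through both clusters, or uses one new path and one stretch of a wire. Disjoint paths in the layered digraph use distinct stretches and distinct new paths in each cluster, so they have congestion at most two.

It remains to join the paired groups by disjoint paths in the layered digraph. We use random intermediate points, following Valiant \cite{Valiant}. For each pair, start at a uniform vertex of its first group and follow the random walk of the first game. Then follow the walk of the second game, conditioned to end at an independent uniform vertex of the second group. By Lemma~\ref{lem:game}, the expected load of a vertex, summed over all pairs, is $O(1/q)$.

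Sample $q$ independent candidates for each pair. By the Chernoff bound, with positive probability each vertex lies on $O(\log w)$ candidates. Then each candidate meets at most $q/2$ others. Haxell's theorem \cite{Haxell} states that a graph of maximum degree $d$, partitioned into classes of size at least $2d$, has an independent transversal. So we can choose one candidate per pair, all disjoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
By Theorem~\ref{thm:main}, there is a cycle of well-linked sets $S_1,\dots,S_\ell$ of width $w=k^{1-o(1)}$ with $\ell\ge C\log^2w+2$. Consecutive clusters can be merged, so Lemma~\ref{lem:crossbar} applies to $S_2,\dots,S_{\ell-1}$, with $n=k^{1-o(1)}$.

(a) Let $F$ have at most $n/2$ vertices. Map them injectively to a set $Y\subseteq B_\ell$. In $S_\ell$, link two disjoint sets of inputs to $Y$. In $S_1$, link the out-neighbours matched to $Y$ to two disjoint sets of outputs. Each vertex of $Y$ now has two incoming and two outgoing paths. No other path meets it, and all other vertices of these two clusters lie on at most two paths. Give each arc of $F$ its own outgoing path at its tail and its own incoming path at its head, and join them using Lemma~\ref{lem:crossbar}. This is a half-integral subdivision of $F$. The cylindrical grid of order $t$ has $2t^2$ vertices and in- and out-degrees at most two, so it is covered.

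(b) Let $t=\lfloor\sqrt n\rfloor$, and let the vertices of $F$ be the two-element subsets of $[t]$. For each $i\in[t]$, add a directed cycle $C_i$ through the subsets containing $i$. All in- and out-degrees equal two, so (a) applies. The images of $C_1,\dots,C_t$ are closed walks, and any two of them share a branch vertex. Every vertex lies on at most two of them. They form a bramble of congestion $2$ and order at least $t/2=k^{1/2-o(1)}$.
\end{proof}

\end{document}
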